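\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\bibpunct{[}{]}{;}{a}{,}{,}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\dt}[1]{\textbf{#1}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\red}{red}

\begin{document}

\title[Fast Isotopic Meshing of Singular Curves]{A Fast Subdivision Algorithm for\\ Isotopic Meshing of Singular Algebraic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(X,Y)$ be a square-free integer polynomial of degree $d$ with $L$-bit coefficients. We compute a straight-line graph that is ambient isotopic to the curve $f=0$, in the unit box or in the whole plane, with $\tO(d^{4+\eps}+d^{3+\eps}L)$ expected bit operations for any fixed $\eps>0$. The output is always correct, and nothing is assumed about the singularities or about the way the curve meets the boundary. The subdivision algorithm of Burr, Choi, Galehouse and Yap for this problem has no complexity bound, and the best bound known for any method was $\tO(d^6+d^5L)$. Our algorithm also lists the sample points of a cylindrical decomposition. For that output the bound is optimal, up to $d^\eps$ and logarithmic factors, once $L$ exceeds a constant times $d\log d$.
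\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\ZZ[X,Y]$ be square-free, of total degree at most $d$, with coefficients of absolute value below $2^L$. We assume $d\ge2$. Let $S\subseteq\RR^2$ be the zero set of $f$, and let $B_0$ be a box. An \dt{isotopic mesh} is a straight-line graph onto which $S\cap B_0$ is carried by an isotopy of $B_0$ that maps each side to itself. Like \citet{bcgy}, we concentrate on this topological requirement and prescribe no Hausdorff distance. The question in this paper is how many bit operations such a mesh costs when $S$ may have arbitrary singularities.

One line of work is \dt{numerical}. The subdivision algorithm of \citet{pv} meshes non-singular curves using only function values and interval arithmetic. \citet{bcgy} extended it to singular algebraic curves, using zero bounds as stopping criteria. Their mesh is correct in a weak sense: it describes a perturbation of $S$ in a slightly enlarged region, and singular points on $\partial B_0$ are excluded. They leave the complexity analysis open. Subdivision of this kind can need exponentially many boxes even for smooth curves \citep{bgt}. Later certified numerical methods, such as \citep{imp,bb}, treat restricted types of singularities.

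A second line of work is \dt{hybrid}. It computes the discriminant of $f$ exactly and then analyzes the fibers over its roots. \citet{msw} reached $\tO(d^6+d^5L)$ expected bit operations in this way. \citet{ks} made that bound deterministic, and \citet{ddrrs} obtained it without changing coordinates. To our knowledge it is still the record. The obstacle is univariate. The discriminant has degree $n\approx d^2$ and coefficients of $\tau\approx dL$ bits, and the best worst-case bound for isolating the roots of such a polynomial has been $\tO(n^2\tau)$ \citep{pan02}; see also \citep{bssy,moroz,fn}. Bivariate systems can be solved faster in symbolic form by a Monte Carlo method \citep{ms}, but that form does not locate the real solutions.

We lower the exponent of $d$ by almost two. To state the result, cut the base of $B_0$ into intervals over whose interiors $S\cap B_0$ is a union of disjoint continuous graphs. A \dt{cylindrical sample} consists of one rational abscissa inside each interval and, over that abscissa, one rational point between any two consecutive graphs.

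\begin{theorem}[Main Theorem]\label{thm:main}
Fix $\eps>0$ and let $B_0=[0,1]^2$. A Las Vegas algorithm computes an isotopic mesh and a cylindrical sample of $S\cap B_0$ with
$$\tO(d^{4+\eps}+d^{3+\eps}L)$$
expected bit operations. The same bound holds for the topology of $S$ in $\RR^2$.
\end{theorem}

A cylindrical sample can require $\Omega(d^3L)$ bits when $L\ge Cd\log d$ (Proposition~\ref{pro:lower}). In that range our running time is therefore almost linear in the worst-case size of the output. Three steps of the proof may be of separate interest.
\begin{itemize}
\item We isolate the roots of an integer polynomial with $\tO(n^{2+\eps}+n^{1+\eps}\tau)$ expected bit operations. Only a few roots can need very high precision, and the data structure of \citet{ku} lets us pay for that precision without paying for the degree as well.
\item We compute the discriminant of $f$ in time almost linear in its worst-case size, with no genericity assumption.
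\item We decide which branches meet at a singular point from their positions and slopes in a nearby regular fiber. No singular fiber is ever solved.
\end{itemize}

In the classification of \citet{bcgy} our algorithm is hybrid, because it computes one discriminant and its square-free part exactly. If exact elimination is disallowed, we obtain the same output deterministically in polynomial time, but without the new bound (Section~\ref{sec:overall}, Remark~2). We do not use the fast factorization theorem of \citet{pan02}, whose running time analysis has recently been questioned \citep{fn}.

\subsection{Overview of Paper}
\begin{itemize}
\item Section~\ref{sec:basic} fixes notation and proves an amortized separation bound.
\item Section~\ref{sec:eval} shows how to evaluate a polynomial at high precision.
\item Section~\ref{sec:roots} gives the subdivision algorithm for roots.
\item Section~\ref{sec:disc} computes the discriminant.
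\item Section~\ref{sec:branch} gives the test for branches that meet.
\item Section~\ref{sec:overall} proves Theorem~\ref{thm:main} and the lower bound.
\item Section~\ref{sec:conc} lists what remains open.
\end{itemize}

\section{Basic Terminology and Algebraic Facts}\label{sec:basic}

We count bit operations on a random access machine. A \dt{Las Vegas} algorithm uses random bits but never returns a wrong answer. The symbol $\tO$ hides powers of the logarithm of the problem size; these powers, and all constants, may depend on $\eps$. We write $\lg=\log_2$ and $\lg^+=\max(0,\lg)$. The closed disc with center $c$ and radius $r$ is $D(c,r)$. Approximate complex numbers have dyadic real and imaginary parts.

For a polynomial $P$, let $\|P\|$ be the sum of the absolute values of its coefficients, and call $\lg\|P\|$ its \dt{size}. If $P=a\prod_{i=1}^n(X-\alpha_i)$, then
$$M(P)=|a|\prod_i\max(1,|\alpha_i|),\qquad |\Disc P|=|a|^{2n-2}\prod_{i\ne j}|\alpha_i-\alpha_j|.$$
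We use Mahler's inequalities $M(P)\le\|P\|\le2^nM(P)$. Passing from an integer polynomial in one or two variables to an integer factor raises the size by at most the sum of the partial degrees.

\dt{Algebraic Facts.} Integer arithmetic and Chinese remaindering take quasi-linear time. So do multiplication, division, multipoint evaluation, interpolation and the extended Euclidean algorithm for univariate polynomials over a prime field. For two univariate integer polynomials of degree $n$ and size $\tau$, the resultant costs $\tO(n^2\tau)$, and the gcd with its cofactors costs $\tO(n^2+n\tau)$ by a Las Vegas algorithm. See \citep[Chapters 6 and 8--11]{gg}. We also use the \dt{transposition principle} \citep[Theorem 13.20]{bcs}: if $t$ linear operations evaluate a linear form in $N$ variables, then $O(t+N)$ operations find its coefficients.

Bounds like the following appear in \citep{ks,ddrrs}.

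\begin{lemma}\label{lem:sep}
Let $R\in\ZZ[X]$ have degree $N\ge1$ and size at most $\tau$, where $\tau\ge N$. Let $\mu_\beta$ be the multiplicity of a root $\beta$. Then, summing over distinct complex roots,
$$\sum_\beta\mu_\beta\sum_{\alpha\ne\beta}\lg^+\frac1{|\alpha-\beta|}\le3N\tau.$$
\end{lemma}

\begin{proof}
Call the sum $E$. Let $P$ be the primitive square-free part of $R$, of degree $p$. We have
$$|\alpha-\beta|\le2\max(1,|\alpha|)\max(1,|\beta|)\min(1,|\alpha-\beta|),$$
and hence $|P'(\beta)|\le2^pM(P)\max(1,|\beta|)^{p-1}\prod_{\alpha\ne\beta}\min(1,|\alpha-\beta|)$. Since $\Res(R,P')$ is a non-zero integer,
$$1\le|\Res(R,P')|\le M(R)^{p-1}\bigl(2^pM(P)\bigr)^N2^{-E}\le2^{3N\tau-E}.\qedhere$$
\end{proof}

\section{Evaluation at High Precision}\label{sec:eval}

Horner's rule spends about $nb$ bit operations to evaluate a polynomial of degree $n$ to $b$ bits. The almost linear algorithms of \citet{moroz} and \citet{ghhks} spread this cost over $n$ points. That does not help when only a few points need a large $b$. Here we remove the factor $n$ for each single point.

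\begin{theorem}[Evaluation]\label{thm:eval}
Let $P\in\ZZ[X,Y]$ have degree less than $m$ in $X$, degree less than $n$ in $Y$, and size at most $\sigma$, where $\sigma\ge m+n$. Let $T\ge mn\sigma$. After a preprocessing of cost $\tO((mn)^\eps T)$, the following query costs $\tO((mn)^\eps(b+\sigma))$: given $b\le T$ and complex $x,y$ of modulus at most $32$, compute $P(x,y)$ within $2^{-b}$. A query reads only $O(b+\sigma)$ digits of $x$ and $y$.
\end{theorem}

We start from a lemma of \citet{ku}, and include the short proof of the version we need.

\begin{lemma}\label{lem:ku}
Fix $v$, and let $p$ be prime. Here $\tO$ also hides powers of $\lg p$.
\begin{enumerate}
\item A polynomial in $\FF_p[Z_1,\dots,Z_v]$ with partial degrees below $s$ can be preprocessed in time $\tO(s^{v+2})$ so that each evaluation costs $\tO(s)$.
\item Given $N$ points $\xi\in\FF_p^v$ with weights $w_\xi\in\FF_p$, all the sums $\sum_\xi w_\xi\xi_1^{e_1}\cdots\xi_v^{e_v}$ with $0\le e_j<s$ can be computed in time $\tO(s^{v+2}+sN)$.
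\end{enumerate}
\end{lemma}

\begin{proof}
Lift all data to integers in $[0,p)$. The answers over $\ZZ$ have $\tO(s)$ bits. They are therefore determined by their residues modulo the primes $q\le B$, for some $B=\tO(s)$ with $B\ge s$. For (1), tabulate the polynomial on all of $\FF_q^v$, one variable at a time, in $O(B^{v+1})$ operations for each $q$. An evaluation is then one look-up for each $q$, followed by Chinese remaindering. For (2), add up the weights that fall on each point of $\FF_q^v$, and sum out one variable at a time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eval}]
Scaling the variables keeps the size $O(\sigma)$, so assume $|x|,|y|\le1$. Fix a large integer $r$ and put $s=\lceil(mn)^{1/r}\rceil+1$. Write the exponents of $X$ and $Y$ in base $s$. This gives an integer polynomial $Q(Z_1,\dots,Z_v)$ with partial degrees below $s$, with $v\le r+2$ and $s^v\le s^2mn$, such that $P(x,y)=Q(x,x^s,\dots,y,y^s,\dots)$.

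To answer a query, compute these $v$ powers to $b+O(\sigma)$ bits. Cut their digits into blocks of length $\sigma$. The $j$th approximation then equals $A_j(2^{-\sigma},\sqrt{-1})$, where $A_j\in\ZZ[U,V]$ is linear in $V$, has degree $O(\beta)$ in $U$ with $\beta=1+b/\sigma$, and has coefficients of $O(\sigma)$ bits. It suffices to compute
$$A=Q(A_1,\dots,A_v)\in\ZZ[U,V]$$
exactly. This polynomial has degrees $O(s\beta)$ and $O(s)$, and size $\tO(s\sigma)$. So it is determined by its values on a grid of $O(s^2\beta)$ points modulo $\tO(s\sigma)$ primes that exceed its degrees. A sieve up to $\tO(sT)$ supplies primes that serve for every $b\le T$.

The preprocessing applies Lemma~\ref{lem:ku}(1) to $Q$ modulo each of these primes, at total cost $\tO(s^5T)$. A query evaluates the $A_j$ on the grid, looks up the values of $Q$, interpolates, and applies Chinese remaindering. This costs $\tO(s^2\beta\cdot s\sigma\cdot s)=\tO(s^4(b+\sigma))$. Take $r\ge5/\eps$.
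\end{proof}

\section{Isolating Roots by Subdivision}\label{sec:roots}

Let $\alpha$ be a simple root of a polynomial $F$. A pair $(z,k)$ \dt{locates} $\alpha$ if $z$ has $O(k)$ bits and
$$|z-\alpha|\le2^{-10k},\qquad|F'(\alpha)|\ge2^{-k},\qquad|\alpha-\beta|\ge2^{1-k}\ \text{ for all roots }\beta\ne\alpha.$$
If $F$ is real, then $\alpha$ is real exactly when $|\operatorname{Im}z|\le2^{-10k}$. We state the result for a family of fibers, which share one preprocessing.

\begin{theorem}[Root Isolation]\label{thm:roots}
Let $g\in\ZZ[X,Y]$ have degree less than $m$ in $X$, degree $n\ge2$ in $Y$, and size at most $\sigma$. Let $x_1,\dots,x_K\in[-2,2]$ be dyadic, and assume $\sigma\ge m+n\lg(nK)$. Suppose each $F_j=g(x_j,\cdot)$ has degree $n$, and that integers $\tau_j\ge\sigma$ with $|\Disc F_j|\ge2^{-n\tau_j}$ are given. Put $T=mn\sigma+n\sum_j\tau_j$.

A Las Vegas algorithm of cost $\tO((mn)^\eps T)$ returns, for each $j$, a list of pairs $(z_\alpha,k_\alpha)$ locating distinct roots $\alpha$ of $F_j$. The list includes all roots in $D(0,2)$ and none outside $D(0,3)$. Moreover
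$$\tau_j\le k_\alpha=O\bigl(\tau_j+\lg^+|F_j'(\alpha)|^{-1}\bigr),\qquad\sum_\alpha k_\alpha=O(n\tau_j).$$
\end{theorem}

Take $m=K=1$ and apply this to a square-free integer polynomial of size $\tau$ and to its reversal. This isolates all its complex roots in expected time $\tO(n^{2+\eps}+n^{1+\eps}\tau)$.

The algorithm is Weyl's quadtree method with accelerated convergence to clusters, as in \citep{renegar,bssy}. Its predicates use the Cauchy sums of \citet{sch}. Randomized exclusion tests that need few values of $F'/F$ were developed by \citet{pan24}. We need to control the sum of the precisions of all evaluations, so we give a complete description and analysis.

\subsection{Normalization}
Choose $y_0$ at random from $\{4,8,\dots,16nK\}$. With probability at least $3/4$, no root of any $F_j$ is within distance $1$ of $y_0$. Assume this for now. Fix $j$ and put
$$F(z)=z^nF_j(y_0+1/z).$$
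Then $F$ has degree $n$, has the same discriminant as $F_j$, and has all its roots in $D(0,1)$. The polynomials $F$ and $F'$, for all $j$, are fibers of two integer polynomials of size $O(\sigma)$. We preprocess these two by Theorem~\ref{thm:eval}.

Let $\tau$ be a constant multiple of $\tau_j$, large enough that $2^\tau$ bounds $\|F\|$ and bounds $|F'|$ and $|F''|$ on $D(0,3)$. For a root $\alpha$ of $F$, put
$$\lambda(\alpha)=\sum_{\beta\ne\alpha}\lg\frac2{|\alpha-\beta|}.$$
Every term is non-negative. If $a$ is the leading coefficient of $F$, the discriminant bound reads $2^{-n\tau}\le|a|^{2n-2}2^{n(n-1)-\sum\lambda(\alpha)}$. Therefore
\begin{equation}\label{eq:energy}
|a|\ge2^{-2\tau},\qquad\sum_\alpha\lambda(\alpha)\le4n\tau,\qquad\lg|F'(\alpha)|^{-1}=\lambda(\alpha)+O(\tau).
\end{equation}

\subsection{Two Predicates}
Let $\ell=\lceil\lg n\rceil$, $q=16\ell^2$ and $\omega=e^{2\pi i/q}$. For $h=0,1$, the \dt{Cauchy sum} with \dt{nodes} $c+\zeta\omega^l$ is
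\begin{equation}\label{eq:cauchy}
S_h(c,\zeta)=\frac1q\sum_{l=0}^{q-1}(\zeta\omega^l)^{h+1}\frac{F'}F(c+\zeta\omega^l)
=\sum_\beta\frac{(\beta-c)^h}{1-((\beta-c)/\zeta)^q}.
\end{equation}
The second form follows from $F'/F=\sum_\beta1/(z-\beta)$ by expanding each term in a geometric series.

\begin{lemma}\label{lem:excl}
Let $\zeta=r2^te^{2\pi i\theta}$, with $t,\theta$ independent and uniform in $[0,1]$. If $D(c,4r)$ contains no root, then $|S_0(c,\zeta)|<1/16$. If $D(c,r)$ contains a root, then $|S_0(c,\zeta)|\ge1/2$ with probability $\Omega(1/\ell)$.
\end{lemma}

\begin{proof}
In the first case $|S_0|\le n/(2^q-1)$. In the second case, let $\mu(t)$ be the number of roots in $D(c,r2^t)$. Since $1\le\mu(0)\le\mu(1)\le2^\ell$, some integer $0\le l<\ell$ satisfies $\mu((l+1)/\ell)\le2\mu$, where $\mu=\mu(l/\ell)$. Condition on the event $l\le t\ell\le l+\frac12$, which has probability $1/(2\ell)$.

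The roots outside $D(c,r2^{(l+1)/\ell})$ contribute at most $n/(2^{8\ell}-1)<1$ to $S_0$. Each of the others contributes a term $1/(1-w)$. Here either $w=0$, or $\arg w$ is uniform and $\lg|w|$ is independently uniform on an interval of length $8\ell$. Thus $w$ has bounded density near $1$, and the term has $L^{3/2}$ norm $O(1)$. It follows that $\|S_0\|_{3/2}=O(\mu)$.

For almost every $t$, the mean of $S_0$ over $\theta$ is $\mu(t)\ge\mu$. By H\"older's inequality,
$$\mu\le\mathbb E|S_0|\le\tfrac12+\|S_0\|_{3/2}\Pr\bigl(|S_0|\ge\tfrac12\bigr)^{1/3}.$$
So the conditional probability is $\Omega(1)$.
\end{proof}

\begin{itemize}
\item Predicate $C_0(c,r)$ draws $\Theta(\ell\lg T)$ independent values of $\zeta$ and computes each $S_0(c,\zeta)$ within $1/16$. It holds if all the results have modulus below $1/4$.
\item Predicate $C_1(c,r,\mu)$ covers the annulus $r/2\le|z-c|\le2r$ by $O(1)$ discs of radius $r/16$ centered in it. It holds if $C_0$ holds for all these discs and $S_0(c,r)$, computed only in that case, rounds to $\mu$.
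\end{itemize}
Each evaluation doubles its precision, drawing more random digits as needed, until the requested accuracy is reached.

Call a run \dt{lucky} if $y_0$ is as assumed, if $C_0(c,r)$ never holds when $D(c,r)$ contains a root, and if no node of any test $C_0(c,r)$ is within $r/T^2$ of a root. We describe and analyze a lucky run first. In such a run, $C_1(c,r,\mu)$ implies that $D(c,r)$ contains exactly $\mu$ roots. Conversely, $C_1(c,r,\mu)$ holds if $\mu$ roots are closer than $r/4$ to $c$ and the rest are at distance at least $4r$.

\subsection{The Subdivision}
A \dt{cluster} is a disc $D(c,\rho/16)$ that contains a non-empty set $Z$ of roots, and such that $D(c,2\rho)$ contains no further root. Here $\rho$ is a power of two. The algorithm keeps a queue of clusters, which initially holds $D(0,1)$. It removes one cluster at a time and applies two steps.

\smallskip
STEP 1: CONTRACTION. Find $\mu=|Z|$ by rounding $S_0(c,\rho/4)$, and set $e=4$. We maintain the invariant that $Z\subseteq D(c,\rho2^{-e})$ and that all other roots are at distance at least $\rho$ from $c$. Replace $c$ by
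$$c+S_1(c,\rho2^{-e/2})/\mu,$$
computed within $\rho2^{-3e}$. By \eqref{eq:cauchy}, $S_1$ differs from $\sum_{\beta\in Z}(\beta-c)$ by at most $2n\rho2^{-eq/2}\le\rho2^{-3e}$. So the new $c$ is within $\rho2^{1-3e}$ of the centroid of $Z$.

Suppose $\mu=1$. Double $e$ and put $\kappa=\lfloor\lg(2^e/\rho)/50\rfloor$. If evaluation with error bounds confirms that
\begin{equation}\label{eq:cert}
\kappa\ge C\tau,\qquad|c|\le2,\qquad|F'(c)|\ge2^{-\kappa},\qquad|F(c)|\le2^{-40\kappa},
\end{equation}
where $C$ is a large constant, report $(c,\kappa)$ and finish with this cluster. Otherwise repeat the replacement. By \eqref{eq:energy}, the test succeeds as soon as $\kappa\ge\lambda(\alpha)+C\tau$, where $Z=\{\alpha\}$.

Suppose $\mu\ge2$. If $C_1(c,\rho2^{-2e},\mu)$ holds, double $e$ and repeat the replacement. If it fails, note that $Z\subseteq D(c,\rho/4)$. Bisection on the exponent then finds $r=\rho2^{-l}$, with $2\le l<2e$, such that $Z\subseteq D(c,r)$ and $C_1(c,r/2,\mu)$ fails. Some root of $Z$ is thus at least $r/8$ from $c$, while the centroid is within $r/16$ of $c$. So $Z$ has diameter at least $r/16$. Go to Step 2.

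\smallskip
STEP 2: SPLITTING. Start with the $O(1)$ grid squares of width $w=r/1024$ that meet $D(c,r)$. Repeat the following until no square is left.
\begin{enumerate}
\item[(a)] Discard each square whose center $c'$ satisfies $C_0(c',w)$.
\item[(b)] Call a remaining square with center $c'$ \dt{isolated} if every remaining center is either within $12w$ of $c'$ or farther than $600w$ from it. While there is such a square, put $D(c',16w)$ into the queue and remove the squares centered within $12w$ of $c'$.
\item[(c)] Split each remaining square into four, and halve $w$.
\end{enumerate}

Throughout Step 2, each root of $Z$ that has not been handed to the queue lies in a current square. All other roots are more than $512w$ away from all current squares. Both statements hold at the start, since $\rho\ge4r$, and (a)--(c) preserve them. A square that survives (a) has a root within $4w$ of its center. Hence each disc queued in (b) is a cluster. Its diameter $32w$ is less than $r/16$, so it contains a proper subset of $Z$.

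A square that reaches (c) is not isolated. So there are roots $\alpha,\beta$, with $\alpha$ within $4w$ of its center, such that
\begin{equation}\label{eq:pair}
4w<|\alpha-\beta|\le608w.
\end{equation}
In particular Step 2 terminates. The clusters form a tree with $n$ leaves, in which every inner node has at least two children.

\subsection{Amortized Cost}

\begin{lemma}\label{lem:cost}
A lucky run on $F$ makes $\tO(n)$ evaluations, whose precisions sum to $\tO(n\tau)$, and $\tO(n\tau)$ further bit operations.
\end{lemma}

\begin{proof}
We charge every Cauchy sum to a root.

First consider the squares that reach (c). Choose sets of roots $N_{-2}\subseteq N_{-1}\subseteq\cdots$, where $N_u$ is maximal with mutual distances at least $2^{-u}$. A root is \emph{born} at the least $u$ for which it lies in $N_u$. Take a square of width $w=2^{-u}$ that reaches (c). The roots in \eqref{eq:pair} are within $w$ of two distinct members of $N_u$, which are at most $610w$ apart. These two cannot both lie in $N_{u-10}$. So one of them, $\gamma$, is born in $(u-10,u]$. It lies within $O(w)$ of the square, and $\lambda(\gamma)\ge u-10$. Charge the tests on the four children to $\gamma$. Each root is charged for $O(1)$ squares, since its birth fixes $w$ up to a constant factor.

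Next consider the clusters. Assign to each leaf of the tree its own root, and to each inner node the leftmost leaf below its second child. Each root is used at most twice. Charge Step 1 and the first squares of Step 2 to the assigned root $\alpha$. Throughout Step 1,
$$\lg(2^e/\rho)=O(\tau+\lambda(\alpha)).$$
For $\mu\ge2$ this holds because $D(c,\rho2^{-e})$ contains a second root. For $\mu=1$ it holds initially, because another root lies within $O(\rho)$ of $\alpha$. Indeed, the square that produced the cluster either was one of the first squares of Step 2 or had a parent satisfying \eqref{eq:pair}. The bound then persists by the stopping rule. Since $\rho\le16$, Step 1 makes $O(\lg T)$ doublings and bisections.

Each root $\alpha$ is therefore charged for $\tO(1)$ nodes. For each such node $z$ there is $s=O(1)$, with $\lg(1/s)\le O(\tau+\lambda(\alpha))$, such that $|z-\alpha|\le s$ and every root is at least $s^2/T^{O(1)}$ from $z$. In Step 2 take $s=\Theta(w)$. In Step 1, for a sum or test of radius $r'\ge\rho2^{-2e}$, take $s=\Theta(\max(r',\rho2^{-e}))$, so that $s^2=O(r')$. Treating the cases $|\alpha-\beta|\le2s$ and $|\alpha-\beta|>2s$ separately, we get $|z-\beta|\ge|\alpha-\beta|^2/T^{O(1)}$ for every root $\beta$. Hence
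$$\lg|F(z)|^{-1}\le2\tau+2\lambda(\alpha)+2\lg(1/s)+O(n\lg T)=\tO(\tau+\lambda(\alpha)).$$
The sums themselves are needed to $O(\tau+\lambda(\alpha))$ bits. So precision $\tO(\tau+\lambda(\alpha))$ suffices for $z$, $F(z)$ and $F'(z)$. The same bound covers the arithmetic on coordinates and the sorting that finds nearby squares in (b). Now sum over $\alpha$ and use \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
By Lemma~\ref{lem:cost} and Theorem~\ref{thm:eval}, a lucky run on all $K$ fibers costs $\tO((mn)^\eps T)$. We may assume that $T$ is large. A run makes $\tO(T)$ tests before its first unlucky event. By Lemma~\ref{lem:excl}, with a suitable constant in $C_0$, each test errs with probability at most $T^{-2}$. A given node falls too close to a given root with probability $O(T^{-4})$. So a run is lucky with probability at least $1/2$.

We abort any run that exceeds the time bound. We accept a run only if each fiber has $n$ reports and the squares circumscribed about their discs $D(c,2^{-38\kappa})$ are disjoint. A plane sweep checks this within the time bound. Otherwise we start again.

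Whether or not the run is lucky, \eqref{eq:cert} and Rouch\'e's theorem, comparing $F$ with $F'(c)(z-c)$, show that $D(c,2^{-38\kappa})$ and $D(c,2^{-2\kappa})$ each contain exactly one root. Thus an accepted run has found all the roots, and a lucky run is accepted. We also reject a run in which some $\kappa$ exceeds a suitable constant times $\tau+\lg^+|F'(c)|^{-1}$, or in which $\sum\kappa$ exceeds a suitable constant times $n\tau$. Neither happens in a lucky run.

Finally, undo the substitution and keep the approximations of modulus at most $5/2$. On $D(0,4)\setminus D(y_0,1/4)$ this changes distances, and derivatives at roots, by factors $2^{O(\tau)}$. For $C$ large, $k=3\kappa$ has all the stated properties.
\end{proof}

\section{Computing the Discriminant}\label{sec:disc}

We return to the curve, and fix notation for the rest of the paper. Put $H=L+d\lg d$. Write $f=c(X)f_1$, where $c$ is the gcd of the coefficients of $f$ as a polynomial in $Y$. Let $g$ be $f_1$ multiplied by those of $Y$ and $Y-1$ that do not already divide it. Then $g$ is square-free, has size $O(H)$, and has no non-constant factor in common with $g_Y$. It is found in expected time $\tO(d^2H)$.

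Let $m\le d$ and $2\le n\le d+2$ be the degrees of $g$ in $X$ and $Y$. Let $a(X)$ be its coefficient of $Y^n$, and let $y_1(X),\dots,y_n(X)$ be its roots. Define
\begin{equation}\label{eq:R}
R_0=a^n\prod_ig_Y(X,y_i)=a^{2n}\prod_{i\ne j}(y_i-y_j),\qquad R=X(X-1)\,c\,R_0.
\end{equation}
These are non-zero integer polynomials of degree $O(d^2)$ and size $O(dH)$, and $a$ divides $R_0$. The roots of $R$ in $[0,1]$ are the \dt{critical values}.

\begin{theorem}\label{thm:disc}
A Las Vegas algorithm computes $R_0$ in time $\tO(d^{3+\eps}H)$.
\end{theorem}

Over finite fields, almost linear algorithms are known for generic resultants \citep{hl} and for the last invariant factor of the Sylvester matrix \citep{villard}. We follow Villard's reduction and power projection. In place of his random linear form we use one that yields the logarithmic derivative of the resultant, the quantity used by \citet{mos} for truncated resultants.

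\begin{proof}
Put $h=g_Y$. Then $R_0$ is the Sylvester determinant of $g$ and $h$, both regarded as having degree $n$ in $Y$. If $m=0$ it is a univariate resultant, so let $m\ge1$. Let $R_1(Y)\ne0$ be the corresponding determinant for degree $m$ in $X$. Draw random integers $x_0,y_0$ of magnitude $O(d^2)$ until
$$g(x_0,y_0)R_0(x_0)R_1(y_0)\ne0.$$
The expected number of trials is $O(1)$, and each costs $\tO(d^2H)$. This integer has $O(dH)$ bits. A sieve gives $O(dH)$ primes that do not divide it, that exceed a large multiple of $d^2$, and whose product exceeds $2\|R_0\|$. It suffices to compute $R_0$ over each of these fields $\FF_p$ in time $\tO(d^{2+\eps})$.

Replace $g$ by $X^mY^ng(x_0+1/X,y_0+1/Y)$, and $h$ likewise. The resultant becomes $R^*=\pm X^{2mn}R_0(x_0+1/X)$. As $R_0(x_0)$ is known, it is enough to find $R^*$ up to a scalar. The new $g$ has distinct roots in $Y$, and:
\begin{itemize}
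\item the coefficient of $X^mY^n$ in $g$ is non-zero;
\item the coefficients of $X^m$ in $g$ and $h$ are coprime in $\FF_p[Y]$;
\item the coefficients $a^*,b^*$ of $Y^n$ in $g$ and $h$ are coprime in $\FF_p[X]$.
\end{itemize}
Let $I=(g,h)\subseteq\FF_p[X,Y]$.

\smallskip
STEP 1: REDUCTION. Each polynomial $\phi$ is uniquely $ug+vh$ with $u,v\in\FF_p(X)[Y]$ and $\deg_Yv<n$. Expand $u$ and $v$ in descending powers of $X$. Over $\FF_p[[1/X]]$, the leading coefficient of $X^{-m}g$ is a unit, and $X^{-m}h$ is invertible modulo $X^{-m}g$. Newton iteration gives the inverse. So if $\phi$ has partial degrees at most $N$, where $N\ge d$, then the terms of $u$ and $v$ down to $X^{-1}$ are obtained by $\tO(N^2)$ operations that are linear in $\phi$.

Let $u_0,v_0$ be the polynomial parts of $u,v$. Then $\phi-u_0g-v_0h$ has degree less than $m$ in $X$, and degree at most $\max(\deg_Y\phi,2n-1)$ in $Y$. Repeat this with the variables exchanged. The result $\red\phi$ is linear in $\phi$, is congruent to $\phi$ modulo $I$, and has degrees less than $2m$ in $X$ and less than $n$ in $Y$.

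\smallskip
STEP 2: A LINEAR FORM. Let $\ell(\phi)\in\FF_p(X)$ be the coefficient of $Y^{n-1}$ in $v$. We claim that $\ell(\phi)$ is a polynomial if $\phi\in I$ and $\deg_Y\phi<2n$. Write $\phi=ug+vh$ with polynomials $u,v$ whose larger $Y$-degree $e$ is minimal. If $e\ge n$, their coefficients of $Y^e$ satisfy $u_ea^*+v_eb^*=0$, so $(u_e,v_e)=t(b^*,-a^*)$ with $t\in\FF_p[X]$. Subtracting $tY^{e-n}(h,-g)$ from $(u,v)$ would lower $e$. Hence $e<n$, and the claim follows by uniqueness.

Let $\Lambda(\phi)$ be the coefficient of $X^{-1}$ in $\ell(\red\phi)$. By the claim, $\Lambda$ vanishes on $I$. For the same reason, $\Lambda(\phi)$ is the coefficient of $X^{-1}$ in $\ell(\phi)$ whenever $\deg_Y\phi<2n$.

Put $J=h_Xg_Y-h_Yg_X$, so $\deg_YJ<2n$. Along a root $y$ of $g$, the derivative of $h(X,y)$ is $J/g_Y$. Differentiating the product formula for $R^*$ and using Lagrange interpolation gives
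\begin{equation}\label{eq:logder}
\frac{(R^*)'}{R^*}=n\frac{(a^*)'}{a^*}+\sum_{g(X,y)=0}\frac{J}{h\,g_Y}(X,y)=\frac{n(a^*)'+\ell(J)}{a^*}.
\end{equation}
Step 1 gives the polynomial part of $\ell(J)$. Its coefficient of $X^{-e-1}$ is $\Lambda(X^eJ)$. By \eqref{eq:logder}, these values for $0\le e\le2mn$ give the first $2mn$ power sums of the roots of $R^*$. Since $p>2mn$, a power series exponential then gives $R^*$ up to a scalar, in time $\tO(d^2)$.

\smallskip
STEP 3: POWER SUMS. Fix a large integer $r$ and put $s=\lceil(2mn+1)^{1/r}\rceil$. By repeated squaring and reduction, find reduced polynomials $\xi_j\equiv X^{s^j}\pmod I$ for $0\le j<r$. If $e=\sum e_js^j$ in base $s$, then $X^e\equiv\prod\xi_j^{e_j}$. This product has partial degrees below some $N=O(sd)$.

For $\phi$ with partial degrees below $N$, we can compute $\Lambda(\phi J)$ from the values of $\phi$ on an $N\times N$ grid by $\tO(N^2)$ linear operations. The transposition principle gives, at the same cost, weights $w_P$ on the grid with $\Lambda(\phi J)=\sum_Pw_P\phi(P)$. Hence
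$$\Lambda(X^eJ)=\sum_Pw_P\prod_j\xi_j(P)^{e_j}.$$
Lemma~\ref{lem:ku}(2) computes all these sums in time $\tO(s^3d^2)$. Take $r\ge\max(2,6/\eps)$.
\end{proof}

\section{Determining the Branches at a Critical Value}\label{sec:branch}

\citet{bcgy} find the branching degree of a singular point inside a box whose size comes from a worst-case bound. Our test needs only the distance from the critical value to the other roots of $R$, and this distance can be amortized. Estimating Puiseux exponents from nearby regular points is familiar from the end games of homotopy continuation, e.g., \citep{hv}. The next lemma gives an explicit distance at which the estimate is guaranteed.

Let $\alpha$ be a critical value. Let $k\ge C_*dH$, where $C_*$ is a large absolute constant, and put $\rho=2^{-k}$. Assume that all other complex roots of $R$ are at distance at least $2\rho$ from $\alpha$. Let $x$ be real, with
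$$\rho^2/2\le|x-\alpha|\le2\rho^2.$$
A \dt{branch} is a complex root $y_i(X)$ of $g$, continued along the real segment from $x$ towards $\alpha$. The constants $0$ and $1$ are branches. The \dt{order} of a difference $\delta=y_i-y_j$, with $i\ne j$, is the number $\nu$ such that $|\delta|\asymp|X-\alpha|^\nu$ as $X\to\alpha$.

\begin{lemma}[Slope Test]\label{lem:slope}
Either $\nu=0$ or $|\nu|\ge1/n^2$. In both cases
$$\left|(x-\alpha)\frac{\delta'(x)}{\delta(x)}-\nu\right|\le\frac1{20n^2}.$$
If $\nu=0$, then also $|\delta(x)/\delta(\alpha)-1|\le1/10$, where $\delta(\alpha)$ denotes the limit.
\end{lemma}

\begin{proof}
Over $0<|X-\alpha|<2\rho$ the roots of $g$ are finite and distinct. So $y_i$ and $y_j$ are single-valued functions of $t$, where $X=\alpha\pm\rho t^e$ for some $e\le n^2$. Choose the sign so that $x$ corresponds to a real $t_0$ with $0<t_0\le(2\rho)^{1/n^2}$. Then $\delta=t^{e\nu}u(t)$, where $e\nu$ is an integer and $u$ is holomorphic and has no zero on $|t|\le1$. This proves the first statement.

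We bound $u$ from above on the disc and from below at $t_0$. Near $\alpha$ we have $|ay_i|\le M(g(X,\cdot))\le2^{O(H)}$, so $\nu\ge-d$. The roots of the integer polynomial $a$ are roots of $R$, so $|a|\ge\rho^d$ on $|t|=1$. By the maximum principle, $|u|<U$ on the unit disc, with $\lg U=O(dk)$. Next, $|R(x)|\ge(\rho^2/2)^{\deg R}$. Bounding all but one of the differences in \eqref{eq:R} by $2\max(1,|y_i|)\max(1,|y_j|)$ gives
\begin{equation}\label{eq:delta}
|\delta(x)|\ge|R(x)|\,2^{-O(dH)}.
\end{equation}
Also $|u(t_0)|\ge|\delta(x)|(\rho/2)^d$. Thus $A=\ln(U/|u(t_0)|)$ is $O(d^2k)$, with a constant that does not depend on $C_*$.

The function $\ln(U/|u|)$ is positive and harmonic, and its gradient has length $|u'/u|$. Since $t_0\le1/2$, Harnack's inequality gives $|u'/u|\le24A$ on $|t|\le1/2$. Now $k/n^2\ge\frac14C_*\lg d$, and
$$n^2At_0=O\bigl(d^6\,(k/n^2)\,2^{-k/n^2}\bigr).$$
So $24At_0\le1/(20n^2)$ if $C_*$ is large. The two estimates follow from
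$$(x-\alpha)\frac{\delta'(x)}{\delta(x)}=\nu+\frac{t_0}e\,\frac{u'(t_0)}{u(t_0)},\qquad\left|\ln\frac{u(t_0)}{u(0)}\right|\le24At_0.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:fiber}
Suppose we have the list of pairs $(z_i,k_i)$ from Theorem~\ref{thm:roots} for $g(x,\cdot)$, with every $k_i\ge C_*H$. Then we can determine the ordered set of distinct roots of $g(\alpha,\cdot)$ in $[0,1]$, and which branches tend to each of them. This takes one evaluation of $g_X$ and $g_Y$ at each $(x,z_i)$, with precision $O(k_i)$, and $\tO(\sum k_i)$ further bit operations.
\end{lemma}

\begin{proof}
We have $|g_Y(x,y_i)|\ge2^{-k_i}$, and the first and second derivatives of $g$ are at most $2^{O(H)}$ nearby. So the evaluations give the slope $y_i'=-g_X/g_Y$ within $2^{-5k_i}$. For two listed branches, $|\delta(x)|\ge2^{1-\min(k_i,k_j)}$. We use an approximation of $x-\alpha$ with relative error at most $1/100$. We then obtain $(x-\alpha)\delta'/\delta$ up to a relative error $1/20$ and an absolute error $1/(20n^2)$. By Lemma~\ref{lem:slope}, comparing its real part with $\pm1/(2n^2)$ gives the sign of $\nu$. Each such test costs $\tO(k_i+k_j)$.

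The polynomial $g(\alpha,\cdot)$ is not zero, and its roots are the finite limits of branches. Every branch with a limit $\eta\in[0,1]$ is in the list. Indeed, if $\eta\ne0$, comparison with the branch $0$ gives $|y_i(x)|\le1.1$ by Lemma~\ref{lem:slope}. If $\eta=0$, comparison with the branch $1$ gives $|y_i(x)|\le0.1$.

Test each non-zero listed branch against the branch $0$, and discard it if $\nu<0$. Test each remaining non-real branch against its conjugate, and discard it unless $\nu>0$. This leaves the listed branches that have a real limit. Sort them by $\operatorname{Re}z_i$. By the last part of Lemma~\ref{lem:slope}, branches with different limits appear in the order of their limits. So testing consecutive branches groups them by limit. Keep the groups from that of the branch $0$ to that of the branch $1$.

The branch $0$ is known exactly, and every other branch takes part in $O(1)$ tests. This gives the cost.
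\end{proof}

\section{Overall Algorithm}\label{sec:overall}

Let $\tau=\lceil C_*dH\rceil$ and $N=\deg R$, so that $N\tau=O(d^3H)$.

\smallskip
PHASE 1: PROJECTION. Compute $c$, $g$ and $R$ as in Section~\ref{sec:disc}. Compute the square-free part $P$ of $R$.

\smallskip
PHASE 2: CRITICAL VALUES. Apply Theorem~\ref{thm:roots} to $P$, with $m=K=1$ and $\sigma=\tau_1=\tau$. For each critical value $\alpha$, located by $(z_\alpha,k_\alpha)$, form the two \dt{sample abscissas}
$$x_\alpha^\pm=\operatorname{Re}z_\alpha\pm2^{-2k_\alpha}.$$
They satisfy the hypotheses of Section~\ref{sec:branch}, and $\pm2^{-2k_\alpha}$ serves as the approximation of $x-\alpha$. At each sample abscissa $x$, use Theorem~\ref{thm:eval} with doubling precision to find the sign of $c(x)$ and an integer $E_x$ with
$$0\le E_x-\lg^+|R(x)|^{-1}\le2.$$
Since $c$ is square-free, $c(\alpha)=0$ exactly when $c(x_\alpha^-)c(x_\alpha^+)<0$.

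\smallskip
PHASE 3: FIBERS. By \eqref{eq:R}, $|\Disc g(x,\cdot)|\ge|R(x)|2^{-O(H)}$. So we may apply Theorem~\ref{thm:roots} to $g$ and all the sample abscissas, with $\sigma=O(H)$ and $\tau_x=\lceil C_*H+E_x/n\rceil$. Then apply Lemma~\ref{lem:fiber} on both sides of each critical value.

\smallskip
PHASE 4: CONSTRUCTION. Let $0=\alpha_0<\dots<\alpha_t=1$ be the critical values. Represent the roots of $g(\alpha_i,\cdot)$ in $[0,1]$ by equally spaced vertices, from height $0$ to height $1$, over the abscissa $i/t$. In the same way, represent the real branches that lie in $B_0$ over $(\alpha_i,\alpha_{i+1})$ by vertices over $(i+\frac12)/t$. Join each of the latter to the vertices of its two limits. Where $c(\alpha_i)=0$, add the vertical edges over $i/t$.

If the factor $Y$ or $Y-1$ was added to $f_1$, delete the edges on that side of $B_0$ and the vertices over the abscissas $(i+\frac12)/t$ there. Keep the vertex over $i/t$ on that side only if $c(\alpha_i)=0$ or a second branch, real or not, tends to it.

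For the cylindrical sample, output the abscissas $x_{\alpha_i}^+$ for $i<t$, and the midpoints between the approximations of consecutive real roots in $[0,1]$ over them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Correctness.} Between consecutive critical values the real roots of $g$ form disjoint continuous graphs, and two of them are the horizontal sides of $B_0$. Phase 3 finds the endpoints of the graphs that lie in $B_0$. The two descriptions of a critical fiber are matched by their order. The deletions in Phase 4 remove exactly the cells that do not belong to $S$.

We construct a homeomorphism $\Phi(x,y)=(\phi(x),\psi_x(y))$ of $B_0$ that takes each cell to its representative. Let $\phi$ be piecewise linear with $\phi(\alpha_i)=i/t$. Over the critical values and the midpoints between them, let $\psi_x$ be the piecewise linear map from roots to vertices. Elsewhere, let $\psi_x$ map the segment between two consecutive branches onto the segment between the corresponding edges. In affine coordinates on these segments, this map is to be an increasing homeomorphism of $[0,1]$. Choose it by interpolating linearly in $x$ between the identity, at the midpoint, and the map induced by $\psi_\alpha$, at the critical value $\alpha$. If the two branches have the same limit, use the identity throughout. Then $\Phi$ is continuous, and $\phi$ and all the $\psi_x$ are increasing. The maps $(1-\theta)\,\mathrm{id}+\theta\Phi$, for $0\le\theta\le1$, have the same properties and form the required isotopy.

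\emph{Cost.} Phase 1 costs $\tO(d^{3+\eps}H)$ by Theorem~\ref{thm:disc} and the gcd bound in Section~\ref{sec:basic}. So does the root isolation in Phase 2. Let $\mu_\beta$ denote multiplicities in $R$. Since $|P'(\alpha)|\ge\prod_{\beta\ne\alpha}|\alpha-\beta|$, Theorem~\ref{thm:roots} and Lemma~\ref{lem:sep} give
$$\sum_\alpha\mu_\alpha k_\alpha=O(N\tau).$$
For $x=x_\alpha^\pm$ we have $|x-\alpha|\ge2^{-2k_\alpha-1}$, and $|x-\beta|\ge|\alpha-\beta|/2$ for every other root $\beta$. Hence
$$E_x\le2\mu_\alpha k_\alpha+N+2+\sum_{\beta\ne\alpha}\mu_\beta\lg^+\frac1{|\alpha-\beta|}.$$
Summing over $\alpha$ and using Lemma~\ref{lem:sep} again, we get $\sum_xE_x=O(d^3H)$.

The evaluations of $R$ and $c$ at $x$ need precision $O(E_x+\tau)$, because $|c(x)|\ge|R(x)|2^{-O(dH)}$. Also $n\sum_x\tau_x=O(d^3H)$. By Theorems~\ref{thm:eval} and~\ref{thm:roots} and Lemma~\ref{lem:fiber}, the rest of Phase 2 and all of Phase 3 cost $\tO(d^{3+\eps}H)$, after renaming $\eps$. Phase 4 writes $\tO(d^3H)$ bits. Since $H=L+d\lg d$, this is the stated bound.

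\emph{The whole plane.} The map $U\mapsto(2U-1)/(U(1-U))$ is an increasing homeomorphism from $(0,1)$ onto $\RR$. Its complex critical values are $\pm2i$. Remove from $f$ the factors $X^2+4$ and $Y^2+4$ if they are present; they have no real zeros. Substitute the map in both variables and clear denominators. The result is square-free, of degree at most $4d$ and size $O(L+d)$. Its mesh, restricted to the open square, describes $S\subseteq\RR^2$. Vertical lines are preserved, so the sample points map back to a cylindrical sample in the original coordinates.
\end{proof}

REMARKS:

1. Any other box whose corners have $b$-bit coordinates is mapped to the unit box by an affine change in each variable. This replaces $L$ by $L+O(db)$.

2. Exact elimination and randomness are needed only for speed. The roots of a polynomial can be approximated deterministically in polynomial time from approximations of its coefficients \citep{sch}. Given $c$ and $g$, approximate the roots of $g(x,\cdot)$ at $O(d^2)$ small integers $x$ with $a(x)\ne0$. The product \eqref{eq:R} gives approximate values of $R$, and interpolation and root approximation then give its zeros to any accuracy. By Lemma~\ref{lem:sep}, the single value $k=3N\tau+1$ serves at all critical values, and it tells us which approximations belong to the same zero. By \eqref{eq:R} and \eqref{eq:delta}, polynomial precision also suffices in the sample fibers. Lemma~\ref{lem:fiber} and Phase 4 then apply unchanged. This variant samples the discriminant numerically and stops by a zero bound, as \citet{bcgy} do. It returns the exact isotopy type in polynomial time, with no condition on $\partial B_0$.

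\subsection{A Lower Bound}

\begin{proposition}\label{pro:lower}
There is a constant $C$ with the following property. For all $d\ge9$ and $L\ge Cd\lg d$, there is a square-free $f$ for which every cylindrical sample in $[0,1]^2$, written as a list of fractions, has $\Omega(d^3L)$ bits.
\end{proposition}

\begin{proof}
Let $m=\lfloor d/3\rfloor$ and $b=\lfloor L/4\rfloor$, and put
$$q=\prod_{j=1}^m(Y-jX+3m^2j^2+j^3),\qquad f=q\,(2^bq-1)(2^bq+1).$$
The three factors are pairwise coprime and have square-free leading forms, so $f$ is square-free. The lines $i$ and $j$ cross at the abscissa $3m^2(i+j)+(i^2+ij+j^2)$. These $\binom m2$ integers are distinct, and each must be a cut point. So a sample has $\Omega(m^2)$ abscissas between them.

Over any abscissa, at most one pair of lines is closer than $1/2$. Let $y$ be the ordinate of any other line, and put $\eta=4^m2^{-b}\le1/4$. At $y\pm\eta$ the values of $q$ have opposite signs and exceed $2^{-b}$ in modulus. So the interval $(y-\eta,y+\eta)$ contains three points of the curve, and hence two sample ordinates. Two distinct fractions this close have denominators whose product is at least $1/(2\eta)$. This costs $\Omega(L)$ bits for each of at least $m-2$ disjoint intervals.

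All these points have coordinates $O(m^4)$. Moving them into the unit box by an affine change in each variable adds $O(d\lg d)$ to the size of $f$. It changes the length of a fraction by at most a constant factor and an additive $O(\lg d)$.
\end{proof}

\section{Conclusion}\label{sec:conc}

An arbitrary real algebraic plane curve can be meshed, with a certified result, in time almost linear in the worst-case size of its discriminant when $L\ge d$. Three questions remain open.

(a) Can the algorithm be made deterministic at the same cost? This would need a deterministic exclusion test and a way around the square-free part of $R$, for which no quasi-linear deterministic algorithm is known \citep{fn}.

(b) Can a purely numerical method reach the same bound? The difficulty is to tell the true multiple roots of $R$ from very tight clusters without refining each of them to the worst-case separation bound.

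(c) Our lower bound concerns cylindrical samples and needs $L\ge Cd\lg d$. We do not know whether the term $d^4$ can be removed for small $L$. Nor do we know whether the isotopy type alone can be found in time closer to the input size $d^2L$.

\end{document}
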